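\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\bfb}{\mathbf b}
\newcommand{\bfm}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Cubic Weyl sums]{Cubic Weyl sums below the three-quarters barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11L15, 11L07, 11K38}
\keywords{Weyl's inequality, exponential sums, theta sums, uniform distribution}

\begin{abstract}
Fix $\eta>0$, and let $\psi$ be a real cubic polynomial whose leading coefficient lies within $q^{-2}$ of a reduced fraction $a/q$ with $X^{1+\eta}\le q\le X^{2-\eta}$. We prove that
$\sum_{1\le x\le X}e^{2\pi i\psi(x)}\ll X^{3/4-c\eta/\log\log X}$,
with an absolute constant $c>0$. This goes below the limit $X^{3/4}$ of Weyl's method by more than any power of $\log X$. The estimate is unconditional, and requires no information about the factorisation of $q$.
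\end{abstract}
\maketitle

\section{Introduction}
Weyl \cite{Wey1916} estimated exponential sums over polynomials by repeated differencing. In large degree his inequality has been superseded by Vinogradov's mean value theorem. In degree three, however, even the sharp form of that theorem \cite{Woo2016} yields only the exponent $5/6$, whereas differencing yields $3/4$. It is a long-standing problem to show that a cubic sum of length $X$ is smaller than $X^{3/4}$ throughout the minor arcs. Our purpose is to prove such an estimate.

Let $\psi(x)=\alpha x^3+\alpha_2x^2+\alpha_1x+\alpha_0$ have real coefficients, and put
\[
f(\psi;X)=\sum_{1\le x\le X}e(\psi(x)),
\]
where $e(z)=e^{2\pi iz}$. Suppose that $a\in\mathbb Z$ and $q\in\mathbb N$ satisfy
\begin{equation}\label{1.1}
(a,q)=1\quad\text{and}\quad|\alpha-a/q|\le q^{-2}.
\end{equation}
Weyl's inequality (see \cite[Lemma 2.4]{Vau1997}) then asserts that
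\begin{equation}\label{1.2}
f(\psi;X)\ll X^{1+\eps}(q^{-1}+X^{-1}+qX^{-3})^{1/4},
\end{equation}
and this gives $f(\psi;X)\ll X^{3/4+\eps}$ when $X\le q\le X^2$.

For the monomial $\alpha x^3$, Vaughan \cite{Vau1986} used Hooley's $\Delta$-function to replace the factor $X^\eps$ by a small positive power of $\log X$. Heath-Brown \cite{HB2010}, developing work of Ringrose, obtained smaller exponents when $q$ factorises suitably. Subject to the $abc$-conjecture, he deduced the bound $O(X^{5/7+\eps})$ for quadratic irrationals $\alpha$. This approach gives nothing for a prime denominator. Kerr \cite{Ker2021} has improved \eqref{1.2} for sums that are short relative to $q$. We know of no estimate in the literature of the shape $o(X^{3/4})$ that covers, for example, all fractions $a/q$ with $q$ a prime of size about $X^{3/2}$.

\begin{theorem}\label{theorem1.1}
There is an absolute constant $c>0$ with the following property. Let $0<\eta\le1/2$, and suppose that \eqref{1.1} holds with $X^{1+\eta}\le q\le X^{2-\eta}$. Then
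\[
f(\psi;X)\ll X^{3/4-c\eta/\log\log X},
\]
where the implicit constant depends only on $\eta$.
\end{theorem}

The estimate is uniform in the lower coefficients of $\psi$. When $\alpha$ has irrationality exponent less than $3$, it applies for all large $X$ with a suitable fixed $\eta$. We have not tried to optimise $c$, and our argument permits $c=10^{-23}$. We stress that we do not obtain a fixed exponent smaller than $3/4$. Our saving comes from an average over the divisors of one integer less than $X$, and so the maximal order of the divisor function limits the method to a gain of the shape recorded above.

For the monomial there is a version valid for all denominators.

\begin{theorem}\label{theorem1.2}
Whenever \eqref{1.1} holds, one has
\[
\sum_{1\le x\le X}e(\alpha x^3)\ll X^{3/4-c/(4\log\log X)}+X(q^{-1}+qX^{-3})^{1/3}.
\]
\end{theorem}

The first term dominates when $X^{3/4+\eps}\le q\le X^{9/4-\eps}$, and in particular on the whole of the classical range $X\le q\le X^2$. We also record a consequence for the problem that motivated Weyl, in which \eqref{1.2} gives the error term $O(X^{3/4+\eps})$.

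\begin{theorem}\label{theorem1.3}
Suppose that \eqref{1.1} holds with $X^{4/3}\le q\le X^{7/4}$. Then, uniformly for intervals $I\subseteq[0,1)$, the number of integers $x$ with $1\le x\le X$ for which the fractional part of $\psi(x)$ lies in $I$ is
\[
X|I|+O\bigl(X^{3/4-c/(50\log\log X)}\bigr).
\]
\end{theorem}

We now outline the proof of Theorem \ref{theorem1.1}. Since
\begin{equation}\label{1.3}
\psi(x+k)-\psi(x-k)=2\alpha k^3+2k\psi'(x),
\end{equation}
one differencing step bounds $|f(\psi;X)|^2/X$ in terms of the mean over $k$ of
\[
T(k)=e(2\alpha k^3)\Theta(2k\psi'),
\]
where $\Theta$ is a quadratic exponential sum, typically of size $X^{1/2}$. Taking absolute values gives the exponent $3/4$. To do better, one must show that the two factors of $T(k)$ do not correlate. Now the shifts $k$ may be restricted to the multiples of any small integer $u$, and the resulting inequality may be averaged over $u$. We take $u=Q/d$, where $Q$ is a small power of $X$ having many prime factors and $d$ is a random divisor of $Q$. When $k=Qh/d$, we then have
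\[
T(k)=e(\gamma_h/d^3)\Theta(R_h/d),\quad\text{where}\quad\gamma_h=2\alpha Q^3h^3\quad\text{and}\quad R_h=2Qh\psi'.
\]
Regard both factors as functions of $d$. Up to a phase $e(\xi/d)$, there are little more than $Q^2$ possibilities for the second. There are about $Q^3$ possibilities for the first, and these occur equally often as $h$ varies. Finally, any given function of $d$ correlates with very few of the phases $e(\xi/d+\gamma/d^3)$. Hence the average over $d$ exhibits cancellation for almost every $h$.

The ingredients have several antecedents. Differencing along a progression is the basis of the $q$-analogue of van der Corput's method (see \cite{HB2010}), though there the common difference is a divisor of $q$. Averaging over dilations underlies the orthogonality criterion of Daboussi and K\'atai \cite{Kat1986}. The sums $\Theta(2k\psi')$ are governed by the Kronecker points on closed horocycles studied by Marklof and Str\"ombergsson \cite{MS2003}. Hille \cite{Hil2026} has recently proved that these points equidistribute, by extracting prime factors from $k$ and classifying the remaining factor by congruence data. We also classify by such data, but need only count the classes. Our large values estimate is a finitary relative of the entropy arguments of Rudolph \cite{Rud1990} and Host \cite{Hos1995}, made effective in \cite{BLMV2009}, and of the iterative method for smooth Weyl sums \cite{Vau1989}.

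We perform the differencing in \S2. In \S3 we construct the random divisor and prove the large values estimate, and in \S4 we count the possibilities for the theta sums. Theorem \ref{theorem1.1} is proved in \S5, and the other two theorems are deduced in \S6.

Statements involving $\eps$ hold for every $\eps>0$. We write $\|\theta\|$ for the distance from $\theta$ to the nearest integer, $\tau$ for the divisor function, and $\E$ for expectation. In \S\S2--5 the hypotheses of Theorem \ref{theorem1.1} are in force, the number $X$ is sufficiently large in terms of $\eta$, and $L=\log X$. Implicit constants there depend at most on $\eta$ and $\eps$. The letter $A$ denotes a positive number depending only on $\eta$, not necessarily the same at each occurrence.

\section{Differencing along progressions}
We first note that small multiples of $\alpha$ inherit a rational approximation. For each $m\in\mathbb N$ there are coprime integers $a_m$ and $q_m$ with
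\begin{equation}\label{2.1}
|m\alpha-a_m/q_m|\le q_m^{-2}\quad\text{and}\quad q/(2m)\le q_m\le2q.
\end{equation}
Indeed, Dirichlet's theorem supplies a coprime pair with $1\le q_m\le2q$ and $|q_mm\alpha-a_m|\le1/(2q)$. If $mq_m<q/2$, then \eqref{1.1} would give $\|mq_m\alpha\|\ge1/q-mq_m/q^2>1/(2q)$, which is impossible.

\begin{lemma}\label{lemma2.1}
When $1\le m\le X^{\eta/4}$ and $X^{2-\eta/2}\le Y\le X^2$, one has
\[
\sum_{1\le z\le Y}\tau(z)\min\{X,\|m\alpha z\|^{-1}\}\ll YL^A.
\]
\end{lemma}

\begin{proof}
An integer $z\le X^2$ has at most $16/\eta$ prime factors exceeding $X^{\eta/8}$, counted with multiplicity. The product of its other prime factors splits into at most $16/\eta+1$ factors, none exceeding $X^{\eta/4}$. Since $\tau$ is submultiplicative, we obtain the familiar bound (compare \cite{Lan1989})
\[
\tau(z)\ll\sum_{k\mid z,\ k\le X^{\eta/4}}\tau(k)^A.
\]
When $k\le X^{\eta/4}$, it follows from \eqref{2.1} that $X\le q_{km}\le Y/k$. The standard reciprocal sum estimate \cite[Lemma 3.2]{Bak1986} therefore gives
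\[
\sum_{1\le z\le Y/k}\min\{X,\|km\alpha z\|^{-1}\}\ll\Bigl(\frac{Y}{kq_{km}}+1\Bigr)(X+q_{km}\log q_{km})\ll\frac{YL}{k}.
\]
The lemma follows on multiplying by $\tau(k)^A$ and summing over $k$.
\end{proof}

It is convenient to work with Gaussian weights. When $R$ is a real quadratic polynomial, write
\[
\Theta(R)=\sum_{x\in\mathbb Z}e^{-\pi x^2/X^2}e(R(x)).
\]
Also, put
\[
F(\psi)=\sum_{x\in\mathbb Z}e^{-\pi x^2/(2X^2)}e(\psi(x)),\qquad T(k)=e(2\alpha k^3)\Theta(2k\psi'),
\]
and $H=\lceil X^{1-\eta/4}\rceil$.

\begin{lemma}\label{lemma2.2}
For each integer $u$ with $1\le u\le X^{\eta/100}$, one has
\[
\sum_{1\le h\le H}|T(uh)|^2\ll HXL^A.
\]
\end{lemma}

\begin{proof}
If $R$ has leading coefficient $\beta$, then by squaring out and applying partial summation we find that
\begin{align*}
|\Theta(R)|^2&\le\sum_{l\in\mathbb Z}e^{-\pi l^2/(2X^2)}\biggl|\sum_{x\in\mathbb Z}e^{-2\pi(x+l/2)^2/X^2}e(2\beta lx)\biggr|\\
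&\ll X+\sum_{1\le l\le XL}\min\{X,\|2\beta l\|^{-1}\}.
\end{align*}
We take $\beta=6\alpha uh$, sum over $h$, and apply Lemma \ref{lemma2.1} with $m=12u$ and $Y=HXL$.
\end{proof}

In the next lemma, the point is that the average over $u$ lies inside the absolute value.

\begin{lemma}\label{lemma2.3}
Let $u$ be any random variable taking integer values in $[1,X^{\eta/100}]$. Then
\[
|F(\psi)|^2\ll\frac{XL}{H}\sum_{1\le h\le H}|\E\,T(uh)|+X^{3/2-\eta/4}L.
\]
\end{lemma}

\begin{proof}
Write $\phi(x)=e^{-\pi x^2/(2X^2)}e(\psi(x))$, and consider first a fixed value of $u$. We have
\[
HF(\psi)=\sum_{x\in\mathbb Z}\sum_{j=1}^H\phi(x+2uj).
\]
Since $2uH\le X$, the terms with $|x|>XL$ contribute $O(1)$. Cauchy's inequality therefore shows that
\begin{align*}
H^2|F(\psi)|^2&\le5XL\sum_{x\in\mathbb Z}\biggl|\sum_{j=1}^H\phi(x+2uj)\biggr|^2+O(1)\\
&=5XL\sum_{|h|\le H}(H-|h|)\sum_{x\in\mathbb Z}\phi(x+uh)\overline{\phi(x-uh)}+O(1).
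\end{align*}
By \eqref{1.3}, the last sum over $x$ is equal to $e^{-\pi(uh/X)^2}T(uh)$. We have $T(0)\ll X$ and $T(-k)=\overline{T(k)}$. On using Lemma \ref{lemma2.2} and Cauchy's inequality to remove the Gaussian factor, we obtain
\[
\frac{|F(\psi)|^2}{XL}\le\frac{10}{H}\operatorname{Re}\sum_{h=1}^H\Bigl(1-\frac hH\Bigr)T(uh)+O\Bigl(\frac XH+\Bigl(\frac{uH}{X}\Bigr)^2X^{1/2}L^A\Bigr).
\]
The error term is $O(X^{1/2-\eta/4})$. The lemma follows by taking the expectation over $u$, and only then applying the triangle inequality.
\end{proof}

\section{A large values estimate}
We next construct the integer $Q$ and its random divisor $d$. Put
\[
r=300,\qquad\delta=1/(17r^2),\qquad y=L^{1/\delta},\qquad B=\lceil160\log y\rceil,
\]
and
\[
n=\Bigl\lfloor\frac{\eta L}{10^5B\log y}\Bigr\rfloor,\qquad W=y^{nB},\qquad K=y^{\delta n/5}.
\]
Since $X$ is large, we have $n\ge1$ and
\begin{equation}\label{3.1}
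(r+1)nB\le L=y^\delta,\qquad X^{\eta/10^6}\le W\le X^{\eta/10^5},\qquad K\le W^{1/2}.
\end{equation}
Moreover,
\begin{equation}\label{3.2}
\log K=\frac{\delta\log W}{5B}\ge10^{-9}\delta^2\frac{\eta L}{\log L}.
\end{equation}

Choose $rnB$ distinct primes from $(y,2y]$. Arrange them in $B$ \emph{blocks}, each consisting of $n$ \emph{rows} of $r$ primes. Let $\mathcal M_j$ be the set of the $r^n$ products obtained by taking one prime from each row of the $j$-th block. Thus $y^n<m\le(2y)^n$ for $m\in\mathcal M_j$.

We also use primes $g_1,\ldots,g_{nB}$ from $(y/2,y]$, not necessarily distinct. Let $t$ be the product of the $g_i$ over a uniformly random subset of the indices $1,\ldots,nB$. When $m\in\mathcal M_j$, a bar denotes inversion modulo $m^3$.

\begin{lemma}\label{lemma3.1}
The primes $g_i$ may be chosen so that, whenever $1\le j\le B$ and $m\in\mathcal M_j$, and $w$ is a complex function with $|w|\le1$, one has
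\begin{equation}\label{3.3}
\sum_{b_1=1}^{m}\sum_{b_3=1}^{m^3}\biggl|\E\,w(t)e\Bigl(\frac{b_1\overline t}{m}+\frac{b_3\overline t^{\,3}}{m^3}\Bigr)\biggr|^4\le y^{13\delta n}.
\end{equation}
\end{lemma}

\begin{proof}
Let $t_1,\ldots,t_4$ be independent copies of $t$, and let $\rho(m)$ be the probability that the residues $x_\nu=\overline{t_\nu}$ satisfy
\begin{equation}\label{3.4}
x_1+x_2\equiv x_3+x_4\pmod m,\qquad x_1^3+x_2^3\equiv x_3^3+x_4^3\pmod{m^3}.
\end{equation}
By orthogonality, the left hand side of \eqref{3.3} is at most $m^4\rho(m)$.

The system \eqref{3.4} has at most $3^nm^8$ solutions in reduced residues modulo $m^3$. For when $p\mid m$, eliminating $x_4$ modulo $p$ gives
\[
3(x_1+x_2)(x_1-x_3)(x_2-x_3)\equiv0\pmod p.
\]
There are therefore at most $3p^8$ choices for $x_1,x_2,x_3$ modulo $p^3$. Each determines $x_4$ modulo $p$ and $x_4^3$ modulo $p^3$, and hence determines $x_4$ modulo $p^3$.

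Now choose the $g_i$ independently and uniformly from the primes in $(y/2,y]$, of which there are at least $y/(3\log y)$. We estimate the mean of $\rho(m)$. Let $S_1,\ldots,S_4$ be the sets of indices defining $t_1,\ldots,t_4$, and let $N_\nu$ be the number of indices lying in $S_\nu$ but in none of the other three sets. Then
\[
\E\,2^{-N_\nu}=(31/32)^{nB}\le y^{-5n}.
\]
The probability that $N_\nu<3n$ for some $\nu$ is thus at most $4\cdot8^ny^{-5n}\le m^{-4}$.

Suppose instead that $S_1,\ldots,S_4$ are given, with $N_\nu\ge3n$ for each $\nu$. Select $3n$ of the indices counted by each $N_\nu$, and fix the primes $g_i$ at all other indices. Then $t_\nu$ is the product of a fixed integer coprime to $m$ and a product $z_\nu$ of $3n$ random primes. The $z_\nu$ are independent, and $z_\nu\le y^{3n}<m^3$. By unique factorisation, the probability that $t_\nu$ lies in any given class modulo $m^3$ is at most
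\[
(3n)!\,(3y^{-1}\log y)^{3n}\le(9ny^{-1}\log y)^{3n}.
\]
Consequently, the mean of $m^4\rho(m)$ is at most
\[
1+3^nm^{12}(9ny^{-1}\log y)^{12n}\le2(20n\log y)^{12n}.
\]
There are $Br^n$ moduli $m$ in all. Since $n\le y^\delta$, the mean of $\sum_mm^4\rho(m)$ is at most $y^{13\delta n}$. Any choice of the $g_i$ for which this sum does not exceed its mean has the required property.
\end{proof}

We fix such a choice. Put $Q_0=g_1\cdots g_{nB}$, and let $Q$ be the product of $Q_0$ with all the primes in the blocks. Our random divisor of $Q$ is
\[
d=tm_1\cdots m_B,
\]
where $m_j$ is uniform on $\mathcal M_j$ and $t,m_1,\ldots,m_B$ are independent. Note that $Q$ is odd, and that
\begin{equation}\label{3.5}
Q_0\le W,\qquad W\le d\le W^3,\qquad W^r\le Q\le W^{r+2}\le X^{\eta/100}.
\end{equation}
When $\bfb=(b_1,b_3)\in\mathbb Z^2$, write
\[
\Psi(\bfb;d)=e(b_1/d+b_3/d^3).
\]
By the class of $\bfb$ \emph{modulo} $k$ we mean the pair consisting of $b_1$ modulo $k$ and $b_3$ modulo $k^3$. There are $k^4$ such classes, and $\Psi(\bfb;d)$ depends only on $\bfb$ modulo $d$.

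\begin{lemma}\label{lemma3.2}
Let $v$ be a complex function with $|v|\le1$. Then at most $W^{22}$ classes $\bfb$ modulo $Q$ satisfy
\begin{equation}\label{3.6}
|\E\,v(d)\Psi(\bfb;d)|\ge y^{-\delta n/2}.
\end{equation}
\end{lemma}

\begin{proof}
We attach to each such class a small amount of auxiliary data, and then show that the data almost determine the class.

Put $\sigma=y^{-\delta n}$, and suppose that $\bfb$ satisfies \eqref{3.6}. For $\bfm\in\mathcal M_1\times\cdots\times\mathcal M_B$, define
\[
\Phi_1(\bfm)=|\E_t\,v(tm_1\cdots m_B)\Psi(\bfb;tm_1\cdots m_B)|.
\]
Let $\Phi_j(m_j,\ldots,m_B)$ be the mean of $\Phi_1(\bfm)$ over $m_1,\ldots,m_{j-1}$. Denote by $\mathcal G$ the set of $\bfm$ for which $\Phi_j(m_j,\ldots,m_B)\ge\sigma$ for $1\le j\le B$. The mean of $\Phi_1$ is at least $\sigma^{1/2}\ge(B+1)\sigma$. For each $j$, the tuples with $\Phi_j<\sigma$ contribute at most $\sigma$ to this mean. Since $\Phi_1\le1$, it follows that $|\mathcal G|\ge\sigma r^{nB}$.

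When $\bfm\in\mathcal G$, let $\mathcal G_j(\bfm)$ be the set of $j$-th coordinates of those elements of $\mathcal G$ that agree with $\bfm$ in the coordinates $j+1,\ldots,B$. Choosing $m_B,m_{B-1},\ldots,m_1$ in turn, each uniformly among the available values, defines a probability measure on $\mathcal G$ under which $\bfm$ has mass $\prod_j|\mathcal G_j(\bfm)|^{-1}$. Hence there is an element $\bfm^*\in\mathcal G$ for which the sets $\mathcal G_j=\mathcal G_j(\bfm^*)$ satisfy
\begin{equation}\label{3.7}
|\mathcal G_1|\cdots|\mathcal G_B|\ge|\mathcal G|\ge\sigma r^{nB}.
\end{equation}

For each $j$, select elements of $\mathcal G_j$ one at a time, for as long as possible, in such a way that each has more than $n/r$ prime factors dividing none of its predecessors. A block contains $rn$ primes, so the selected set $\mathcal N_j$ has at most $r^2$ elements. Call a prime of the $j$-th block \emph{uncovered} if it divides no element of $\mathcal N_j$. Suppose that the $i$-th row of this block contains $z_{ij}$ uncovered primes. Every element of $\mathcal G_j$ has at most $n/r$ uncovered prime factors. On weighting each element of $\mathcal M_j$ by a factor $1/2$ for each uncovered prime dividing it, we deduce that
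\[
2^{-n/r}|\mathcal G_j|\le\prod_{i=1}^n\Bigl(r-\frac{z_{ij}}2\Bigr)\le r^n\exp\Bigl(-\frac1{2r}\sum_{i=1}^nz_{ij}\Bigr).
\]
Multiplying over $j$ and comparing with \eqref{3.7}, we see that the total number of uncovered primes is at most
\[
2nB\log2+2r\delta n\log y\le2nB.
\]
The data attached to $\bfb$ are $\bfm^*,\mathcal N_1,\ldots,\mathcal N_B$. Since $y$ is large, the number of possibilities for these is at most
\[
r^{nB}(r^n+1)^{r^2B}\le y^{nB}=W.
\]

Now fix the data, and count the classes $\bfb$ to which they are attached. Let $Q_1$ be the product of $Q_0$ with those primes in the blocks that are uncovered or divide $m_1^*\cdots m_B^*$. Then $Q_1\le W(2y)^{3nB}\le W^5$, and so there are at most $W^{20}$ choices for $\bfb$ modulo $Q_1$. We fix one, and treat the blocks in increasing order.

Suppose that $\bfb$ has also been fixed modulo every prime in the first $j-1$ blocks, and let $m\in\mathcal N_j$. Put
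\[
s=m_1\cdots m_{j-1}m_{j+1}^*\cdots m_B^*,
\]
where $m_1,\ldots,m_{j-1}$ are random. For all values of $t$ and $s$, the class of $\bfb$ modulo $ts$ is already fixed, and $(ts,m)=1$. The Chinese remainder theorem therefore gives
\[
v(tsm)\Psi(\bfb;tsm)=w_s(t)e\Bigl(\frac{b_1\overline s\,\overline t}{m}+\frac{b_3\overline s^{\,3}\overline t^{\,3}}{m^3}\Bigr),
\]
where the functions $w_s$ are bounded by $1$ and depend only on choices already made. Since $m\in\mathcal G_j$, we have $\Phi_j(m,m_{j+1}^*,\ldots,m_B^*)\ge\sigma$. By H\"older's inequality, therefore,
\[
\sigma^4\le\E_s\biggl|\E_t\,w_s(t)e\Bigl(\frac{b_1\overline s\,\overline t}{m}+\frac{b_3\overline s^{\,3}\overline t^{\,3}}{m^3}\Bigr)\biggr|^4.
\]
The map $(b_1,b_3)\mapsto(b_1\overline s,b_3\overline s^{\,3})$ permutes the classes modulo $m$. Lemma \ref{lemma3.1} thus shows that there are at most $\sigma^{-4}y^{13\delta n}=y^{17\delta n}$ choices for $\bfb$ modulo $m$.

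Once these choices have been made for all $m\in\mathcal N_j$, the class of $\bfb$ is fixed modulo every prime in the $j$-th block, because the uncovered primes divide $Q_1$. The $B$ blocks together contribute at most $y^{17\delta nr^2B}=W$ choices. The total number of classes is therefore at most $W\cdot W^{20}\cdot W=W^{22}$.
\end{proof}

A truncation removes the hypothesis that $v$ be bounded.

\begin{lemma}\label{lemma3.3}
Let $v$ be any complex function. Then all but at most $W^{22}$ classes $\bfb$ modulo $Q$ satisfy
\begin{equation}\label{3.8}
|\E\,v(d)\Psi(\bfb;d)|\le K^{-1}\bigl(\E|v(d)|^2\bigr)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We may suppose that $\E|v(d)|^2=1$. The values of $d$ with $|v(d)|>2K$ contribute at most $1/(2K)$ to the left hand side. Put $v_0(d)=0$ for these values, and $v_0(d)=v(d)/(2K)$ otherwise. If \eqref{3.8} fails, then
\[
|\E\,v_0(d)\Psi(\bfb;d)|\ge(2K)^{-2}\ge y^{-\delta n/2},
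\]
and Lemma \ref{lemma3.2} applies.
\end{proof}

\section{The approximation of the theta sums}
We now count the functions $d\mapsto\Theta(R/d)$. Put $D=W^3$, and call a real number $\beta$ \emph{regular} when $\|s\beta\|>1/X$ for all integers $s$ with $1\le s\le X/D$. We begin by finding a rational approximation for which the associated Gauss sums take their simplest form.

\begin{lemma}\label{lemma4.1}
When $\beta$ is regular, there are integers $k$ and $s$, with $s$ odd, such that
\[
(k,sQ)=1,\qquad X/D\le s\le XD\qquad\text{and}\qquad|s\beta-k|\le3D/X.
\]
\end{lemma}

\begin{proof}
By Dirichlet's theorem, there are coprime integers $k_1$ and $s_1$ with $1\le s_1\le X$ and $|s_1\beta-k_1|\le1/X$. Regularity gives $s_1>X/D$. Choose $k_2$ and $s_2$ with $k_1s_2-k_2s_1=1$ and $1\le s_2\le s_1$. Then
\[
|s_2\beta-k_2|\le(s_2/s_1)|s_1\beta-k_1|+1/s_1\le2D/X.
\]
Consider the pairs $(k,s)=(ik_1+k_2,is_1+s_2)$ with $1\le i\le y/2$. Each is coprime and satisfies the required inequalities. Since $(s_1,s_2)=1$, the integer $s$ is odd for at least $y/5$ values of $i$. Every prime factor of $Q$ exceeds $y/2$, and so, since $(k_1,k_2)=1$, it divides $k$ for at most one value of $i$. By \eqref{3.1}, the integer $Q$ has fewer than $y/5$ prime factors. A suitable $i$ therefore exists.
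\end{proof}

\begin{lemma}\label{lemma4.2}
There is a set $\mathcal V$ of at most $Q^2D^{76}$ complex functions with the following property. Whenever $R$ is a real quadratic polynomial with regular leading coefficient, there exist $v\in\mathcal V$ and $\xi\in\mathbb R$ such that
\[
\Theta(R/d)=e(\xi/d)v(d)+O(X^{1/2}D^{-1})
\]
for all divisors $d$ of $Q$ with $d\le D$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemma4.1} to the leading coefficient of $R$, and put $\kappa=X/s$. We may write
\[
R(x)=(kx^2+l_0x)/s+\lambda(x/X)^2+\mu x/X+\beta_0,
\]
where $l_0\in\mathbb Z$ and
\begin{equation}\label{4.1}
D^{-1}\le\kappa\le D,\qquad|\lambda|\le3D^2,\qquad|\mu|\le D.
\end{equation}
Poisson summation in the residue classes modulo $sd$ gives
\begin{equation}\label{4.2}
\Theta(R/d)=e(\beta_0/d)\frac{X}{sd}\sum_{l\in\mathbb Z}G(l)\,I\Bigl(\frac\lambda d,\frac{\mu-\kappa l}d\Bigr),
\end{equation}
where
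\[
G(l)=\sum_{x=1}^{sd}e\Bigl(\frac{kx^2+(l_0+l)x}{sd}\Bigr)\quad\text{and}\quad I(\theta_2,\theta_1)=\int_{\mathbb R}e^{-\pi z^2}e(\theta_2z^2+\theta_1z)\,{\rm d}z.
\]
The function $I$ and its first partial derivatives are bounded. Evaluating the Gaussian integral shows further that
\[
|I(\theta_2,\theta_1)|\le\exp\bigl(-\pi\theta_1^2/(1+4\theta_2^2)\bigr).
\]
When $|l|>D^4$, it follows from \eqref{4.1} that the integral in \eqref{4.2} has modulus at most $\exp(-l^2/(50D^6))$.

Choose an integer $k^*$ with $4kk^*\equiv-1\pmod{sQ}$. Since $sd$ is odd and coprime to $k$, we may complete the square and apply Gauss's evaluation to obtain
\[
G(l)=\chi(d)(sd)^{1/2}e\Bigl(\frac{k^*(l_0+l)^2}{sd}\Bigr).
\]
Here $\chi(d)$ is the Jacobi symbol $\bigl(\frac k{sd}\bigr)$, multiplied by $\sqrt{-1}$ when $sd\equiv3\pmod4$. Put
\[
\xi=\beta_0+k^*l_0^2/s,\qquad\xi_1=2k^*l_0/s,\qquad\xi_2=k^*/s,
\]
and observe that these numbers do not depend on $d$. We infer from \eqref{4.2} that
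\[
\Theta(R/d)=e(\xi/d)X^{1/2}\chi(d)U(d)+O(X^{1/2}D^{-1}),
\]
where
\[
U(d)=(\kappa/d)^{1/2}\sum_{|l|\le D^4}e\Bigl(\frac{\xi_1l+\xi_2l^2}d\Bigr)I\Bigl(\frac\lambda d,\frac{\mu-\kappa l}d\Bigr).
\]

Since $d\mid Q$, we may reduce $\xi_1$ and $\xi_2$ modulo $Q$, and so suppose that both lie in $[0,Q]$. Regard $U(d)$ as a function of the five parameters $\xi_1,\xi_2,\kappa,\lambda,\mu$, on the box defined by this condition and \eqref{4.1}. Its first partial derivatives are $O(D^{13})$, uniformly in $d$. Rounding the parameters to a grid of mesh $D^{-14}$ in the box therefore alters $U(d)$ by $O(D^{-1})$. This grid has $O(Q^2D^{74})$ points.

Finally, the function $\chi$ is determined by $s$ modulo $4$, by $\bigl(\frac ks\bigr)$, and by the symbols $\bigl(\frac kp\bigr)$ with $p\mid Q$. The number of possibilities for $\chi$ is thus at most $2^{(r+1)nB+2}\le D$. We take $\mathcal V$ to consist of the functions $X^{1/2}\chi U$, with the parameters of $U$ lying on the grid. There are $O(Q^2D^{75})$ of these, and the lemma follows.
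\end{proof}

\section{The proof of Theorem \ref{theorem1.1}}
We apply Lemma \ref{lemma2.3} with $u=Q/d$, as \eqref{3.5} permits. On writing $\gamma_h=2\alpha Q^3h^3$ and $R_h=2Qh\psi'$, we have
\begin{equation}\label{5.1}
T(Qh/d)=e(\gamma_h/d^3)\Theta(R_h/d).
\end{equation}
Let $\mathcal B$ be the set of residues $b_3$ modulo $Q^3$ such that \eqref{3.8} fails for some $b_1\in\mathbb Z$ and some $v\in\mathcal V$. By Lemmata \ref{lemma3.3} and \ref{lemma4.2}, together with the bound $Q\ge W^{300}$, one has
\begin{equation}\label{5.2}
|\mathcal B|\le Q^2D^{76}W^{22}=Q^2W^{250}\le Q^3W^{-1}.
\end{equation}
Call an integer $h$ with $1\le h\le H$ \emph{exceptional} if either the leading coefficient $6\alpha Qh$ of $R_h$ is not regular, or $\lfloor\gamma_h\rfloor$ lies in $\mathcal B$ modulo $Q^3$.

We shall need the Erd\H os--Tur\'an inequality \cite[Corollary 1.1]{Mon1994}. This states that, for any $M\ge1$, the number of the points $\theta_1,\ldots,\theta_N$ lying in an interval $I$ modulo $1$ is
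\begin{equation}\label{5.3}
N|I|+O\biggl(\frac NM+\sum_{1\le m\le M}\frac1m\biggl|\sum_{j=1}^Ne(m\theta_j)\biggr|\biggr).
\end{equation}

\begin{lemma}\label{lemma5.1}
The number of exceptional integers is $O(HW^{-1})$.
\end{lemma}

\begin{proof}
If $6\alpha Qh$ is not regular, then $\|6\alpha Qhs\|\le1/X$ for some $s$ with $1\le s\le X/D$. By Lemma \ref{lemma2.1}, the number of such $h$ is at most
\[
X^{-1}\sum_{1\le z\le HX/D}\tau(z)\min\{X,\|6Q\alpha z\|^{-1}\}\ll HD^{-1}L^A\ll HW^{-1}.
\]

Next, prescribing $\lfloor\gamma_h\rfloor$ modulo $Q^3$ confines $2\alpha h^3$ to an interval of length $Q^{-3}$ modulo $1$. When $1\le m\le Q^3$, it follows from \eqref{2.1} and \eqref{3.5} that $H\le q_{2m}\le H^2$. Weyl's inequality \eqref{1.2} then gives
\[
\sum_{1\le h\le H}e(2m\alpha h^3)\ll H^{3/4+\eps}.
\]
By \eqref{5.3} with $M=Q^3$, each residue is attained by $O(HQ^{-3})$ values of $h$. The lemma now follows from \eqref{5.2}.
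\end{proof}

\begin{lemma}\label{lemma5.2}
One has
\[
\sum_{1\le h\le H}|\E\,T(Qh/d)|\ll HX^{1/2}K^{-1}L^A.
\]
\end{lemma}

\begin{proof}
Write $N(h)=(\E|T(Qh/d)|^2)^{1/2}$. Lemma \ref{lemma2.2} shows that
\begin{equation}\label{5.4}
\sum_{1\le h\le H}N(h)^2\ll HXL^A.
\end{equation}
By Cauchy's inequality and Lemma \ref{lemma5.1}, the exceptional integers contribute $O(HX^{1/2}W^{-1/2}L^A)$. This is acceptable, since $K\le W^{1/2}$.

Suppose that $h$ is not exceptional. Let $v\in\mathcal V$ and $\xi$ be associated with $R_h$ by Lemma \ref{lemma4.2}. Then
\[
\bigl(\E|v(d)|^2\bigr)^{1/2}\ll N(h)+X^{1/2}D^{-1}.
\]
Put $\bfb=(\lfloor\xi\rfloor,\lfloor\gamma_h\rfloor)$. Since $W\le d\le D$, we see from \eqref{5.1} that
\[
T(Qh/d)=v(d)\Psi(\bfb;d)+O\bigl(W^{-1}|v(d)|+X^{1/2}D^{-1}\bigr).
\]
The residue $\lfloor\gamma_h\rfloor$ does not lie in $\mathcal B$, and so \eqref{3.8} holds for this $v$ and $\bfb$. Consequently,
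\[
\E\,T(Qh/d)\ll K^{-1}\bigl(N(h)+X^{1/2}\bigr).
\]
We complete the proof by summing over $h$ and applying Cauchy's inequality with \eqref{5.4}.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.1}]
Since $K\le X^{\eta/4}$, Lemmata \ref{lemma2.3} and \ref{lemma5.2} give
\[
F(\psi)\ll X^{3/4}K^{-1/2}L^A,
\]
uniformly in the lower coefficients of $\psi$. It remains to remove the Gaussian weight. Put $\psi_\theta(x)=\psi(x)+\theta x$ and
\[
\Lambda(\theta)=\sum_{1\le x\le X}e^{\pi x^2/(2X^2)}e(-\theta x).
\]
Partial summation shows that $\Lambda(\theta)\ll\min\{X,\|\theta\|^{-1}\}$. By orthogonality, therefore,
\[
f(\psi;X)=\int_0^1F(\psi_\theta)\Lambda(\theta)\,{\rm d}\theta\ll X^{3/4}K^{-1/2}L^A.
\]
By \eqref{3.2}, the right hand side is $O(X^{3/4}K^{-1/4})$, and the theorem follows with any $c\le10^{-9}\delta^2/4$.
\end{proof}

\section{The proof of Theorems \ref{theorem1.2} and \ref{theorem1.3}}
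The remaining conclusions require only Theorem \ref{theorem1.1} and classical estimates.

\begin{proof}[The proof of Theorem \ref{theorem1.2}]
By Dirichlet's theorem, there are coprime integers $b$ and $s$ with $1\le s\le X^{7/4}$ and $|s\alpha-b|\le X^{-7/4}$. If $s\ge X^{5/4}$, the conclusion follows from Theorem \ref{theorem1.1} with $\eta=1/4$.

Otherwise, the number $Z=s+X^3|s\alpha-b|$ is at most $2X^{5/4}$. The major arc estimates of \cite[Theorems 4.1 and 4.2 and Lemma 2.8]{Vau1997} give
\[
\sum_{1\le x\le X}e(\alpha x^3)\ll XZ^{-1/3}+s^\eps Z^{1/2}\ll XZ^{-1/3}+X^{2/3}.
\]
If $b/s=a/q$, then $Z\ge q$. If not, then
\[
1\le|as-bq|\le s/q+q|s\alpha-b|\le Z(q^{-1}+qX^{-3}).
\]
In both cases $Z^{-1}\le q^{-1}+qX^{-3}$, and the theorem follows.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.3}]
When $1\le m\le X^{3/10}$, the approximation \eqref{2.1} satisfies $\frac12X^{31/30}\le q_m\le2X^{7/4}$. Hence, for large $X$, Theorem \ref{theorem1.1} applies to $m\psi$ with $\eta=1/40$. On taking $M=X^{3/10}$ in \eqref{5.3}, we obtain the error term
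\[
O\bigl(X^{7/10}+X^{3/4-c/(40\log\log X)}\log X\bigr),
\]
which is of the size claimed.
\end{proof}

\end{document}
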